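\documentclass[reqno,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\atm}{\mathcal{A}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rad}{Rad}

\begin{document}

\title[Normal subgroups, bireversible automata and lattices]{Normal subgroups, bireversible automata and lattices in products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a normal subgroup theorem for all cocompact lattices in a product of two locally finite trees, with no hypothesis on the projections. Every quotient of such a lattice is obtained from a cocompact lattice in a product of two graphs by factoring out elements with finite conjugacy classes. The same method shows that the locally finite, torsion and amenable radicals of a bireversible automaton group are self-similar up to finite index.
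\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Glasner and Mozes discovered that the transitions of a bireversible automaton are the squares of a complex covered by a product of two trees~\cite{GM05}. The fundamental group of this complex is a cocompact lattice in the product, and the automaton group is the group induced on one tree by a vertex stabilizer. Applying this to arithmetic lattices, they realized free groups and Kazhdan groups by finite automata. A related description of bireversible automata, as commensurators of a free group acting on its Cayley tree, had been given in~\cite{MNS00}.

The basic structural fact about lattices in products is the normal subgroup theorem. It is due to Margulis for algebraic groups~\cite{Mar91}, to Burger and Mozes for products of trees with sufficiently transitive projections~\cite{BM00}, and to Bader and Shalom for products of locally compact groups~\cite{BS06}. In the last of these forms it says that if a normal subgroup $N$ of an irreducible cocompact lattice $\Gamma$ has cocompact closure in each factor, then $\Gamma/N$ is finite, apart from an abelian obstruction. These proofs show separately that $\Gamma/N$ is amenable and that it has property~(T); see~\cite{Sha00} for the second half. They detect when a quotient is small, but do not describe the other quotients.

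Many of the lattices arising from automata do have other quotients. Bondarenko, D'Angeli and Rodaro found a bireversible automaton generating the lamplighter group $\Z/3\Z\wr\Z$~\cite{BDR16}. Skipper and Steinberg used rational series over finite rings to realize $A\wr \Z$ for a large class of finite abelian groups $A$~\cite{SS20}, and Francoeur dealt with every non-trivial $A$~\cite{Fra23}. More recently, Caprace and Vast obtained bireversible automata, and ascending chains of irreducible lattices, from affine groups over function fields~\cite{CV26}. In each case the automaton group has an infinite normal subgroup of lamps, and the lattice has infinite normal subgroups of infinite index. The known general restrictions on bireversible automaton groups, such as those on growth~\cite{Kli18} and distortion~\cite{Fra25}, say little about normal subgroups.

In this paper we consider arbitrary normal subgroups of arbitrary cocompact lattices in a product of two trees or, more generally, of two connected locally finite graphs $Y_1$ and $Y_2$. Let $N$ be normal in such a lattice $\Gamma$, and let $N^\flat$ be generated by the elements of $N$ that fix a vertex of $Y_1$ or of $Y_2$. It is easy to see that $N/N^\flat$ consists of elements with finite conjugacy classes in $\Gamma/N^\flat$, so the problem is to understand $N^\flat$.

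Our main result, Theorem~\ref{thm:main}, is that $\Gamma/N^\flat$ acts properly and cocompactly on the product of the two quotient graphs $N^\flat\backslash Y_1$ and $N^\flat\backslash Y_2$. In particular, $N^\flat$ is a cocompact lattice in the product of the closures of its projections, and $\Gamma/N^\flat$ is quasi-isometric to a direct product. For the lattice of a bireversible automaton there is a purely algebraic consequence: in every finitely presented quotient, the subgroup generated by the states meets the subgroup generated by the letters in a virtually central subgroup. The classical theorem for these lattices is the case in which both quotient graphs are finite.

The proof uses neither amenability nor property~(T). Its source is the Perron--Frobenius principle that the top of the spectrum of a graph gains nothing new in a finite cover. We use this to show that if a normal subgroup of a cocompact lattice is commensurated, together with the lattice, by a finitely generated group of graph automorphisms, then it is cocompact in each orbit of its normal closure. The closest earlier work known to us concerns dense commensurators~\cite{CS14} and commensurators of normal subgroups of lattices in Lie groups~\cite{FMvL24}. There, as in the normal subgroup theorem, the conclusion is that a certain index is finite.

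The same result has consequences for the automaton group itself. We characterize the normal subgroups of a bireversible automaton group that have finite index in a self-similar subgroup (Theorem~\ref{thm:selfsimilar}). They include the locally finite, torsion, elementary amenable and amenable radicals. Thus, up to finite index, each of these radicals is a directed union of bireversible automaton groups. Over a two-letter alphabet it follows that every locally finite normal subgroup is nilpotent of class at most~$2$. Over larger alphabets we show that such a subgroup need not be virtually solvable, and hence that the Tits alternative fails for bireversible automaton groups. We do not settle whether a bireversible automaton can generate an infinite torsion group.

Section~\ref{sec:automata} collects what we need about automata and actions on graphs. Section~\ref{sec:spectrum} contains the spectral argument. It is applied to lattices in Section~\ref{sec:lattices} and to automaton groups in Section~\ref{sec:radicals}. We end with examples.

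\section{Automata}\label{sec:automata}
A general reference for this section is~\cite{Nek05}. A \emph{(Mealy) automaton} $\atm=(Q,X,\delta,\lambda)$ consists of a finite set of states $Q$, a finite alphabet $X$ and maps $\delta\colon Q\times X\to Q$ and $\lambda\colon Q\times X\to X$. We write $\delta_x(q)=\delta(q,x)$ and $\lambda_q(x)=\lambda(q,x)$. The automaton is \emph{invertible} if each $\lambda_q$ is a permutation. In that case the rule $q(xw)=\lambda_q(x)\,\delta_x(q)(w)$ makes each state into an automorphism of the rooted tree $X^*$, and these automorphisms generate the \emph{automaton group} $\mathbb G(\atm)$.

The \emph{section} $g|_v$ of a tree automorphism $g$ at $v\in X^*$ is defined by $g(vw)=g(v)g|_v(w)$. One has
\begin{equation}\label{eq:sections}
(gh)|_v=g|_{h(v)}h|_v,\qquad (g^{-1})|_{g(v)}=(g|_v)^{-1}.
\end{equation}
A group of tree automorphisms is \emph{self-similar} if it contains the sections of its elements. The inverses of the states of $\atm$ are the states of the \emph{inverse automaton} $\atm^{-1}$. An invertible automaton is \emph{reversible} if each $\delta_x$ is a permutation, and \emph{bireversible} if both it and its inverse are reversible.

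All graphs below are simple, connected and locally finite, and we identify a graph with its vertex set. Actions on graphs are by automorphisms and need not be faithful. The stabilizer of a vertex $v$ in $G$ is denoted by $G_v$. An action is \emph{geometric} if it has finite vertex stabilizers and finitely many vertex orbits. By the \v{S}varc--Milnor lemma, a group acting geometrically is finitely generated and quasi-isometric to the graph. Two subgroups are \emph{commensurable} if their intersection has finite index in both. A subgroup is \emph{commensurated} by $\Gamma$ if it is commensurable with each of its $\Gamma$-conjugates.

If $\atm$ is bireversible, then the group
\[\Gamma(\atm)=\langle Q\sqcup X\mid qx=\lambda_q(x)\delta_x(q)\text{ for }q\in Q,\ x\in X\rangle\]
acts on two locally finite trees, with vertex sets $\Gamma(\atm)/\langle X\rangle$ and $\Gamma(\atm)/\langle Q\rangle$. Its action on the vertices of their product is free and transitive~\cite{GM05}.

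We shall also use an action on the Cayley graph of $G=\mathbb G(\atm)$, a point of view developed in~\cite{MNS00,Fra25}. Let $S\subseteq G$ consist of the states and their inverses, and let $Y_G$ be the graph on $G$ in which $g$ is joined to $sg$ for $s\in S\setminus\{1\}$. The group $G$ acts geometrically on $Y_G$ by $\rho_h(g)=gh^{-1}$. For $x\in X$, define $\sigma_x\colon G\to G$ by $\sigma_x(g)=g|_x$.

\begin{lemma}\label{lem:sigma}
Let $\atm$ be bireversible. Then each $\sigma_x$ is an automorphism of $Y_G$ that fixes $1$ and commensurates $\rho(G)$. Moreover,
\begin{equation}\label{eq:conj}
\sigma_x\rho_h\sigma_x^{-1}=\rho_{h|_x}\qquad\text{for all } h\in\Stab_G(x).
\end{equation}
\end{lemma}
\begin{proof}
Clearly $\sigma_x(1)=1$. Since $\atm$ and $\atm^{-1}$ are reversible, $\sigma_y(S)=S$ for every $y\in X$. Hence $\sigma_x(Sg)=S\sigma_x(g)$ by \eqref{eq:sections}. By induction on the radius, $\sigma_x$ maps each ball around $1$ onto itself. Balls are finite, so $\sigma_x$ is a bijection, and it is then a graph automorphism. If $h(x)=x$, then $(gh^{-1})|_x=g|_x(h|_x)^{-1}$, which is \eqref{eq:conj}. Thus $\sigma_x$ conjugates $\rho(\Stab_G(x))$ to a subgroup of $\rho(G)$. This subgroup has finitely many orbits on $Y_G$, so it has finite index.
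\end{proof}

\begin{lemma}\label{lem:union}
Every self-similar subgroup $K$ of a bireversible automaton group is a directed union of groups generated by bireversible automata over the same alphabet.
\end{lemma}
\begin{proof}
Let $Q'$ be the set of all sections of the elements of a finite subset of $K$. It is finite, because the maps $\sigma_x$ preserve word length. Both $Q'$ and $(Q')^{-1}$ are mapped into themselves by each $\sigma_x$, and so are permuted by it. Hence $Q'$ is the state set of a bireversible automaton.
\end{proof}

\section{The top of the spectrum and commensurated subgroups}\label{sec:spectrum}
Let $Y$ be a graph of bounded degree and let $N$ be a group acting on $Y$ with finite vertex stabilizers. We denote by $\ell^2_N$ the real Hilbert space of $N$-invariant functions $f\colon Y\to\mathbb R$ for which
\[\|f\|_N^2=\sum_{v\in N\backslash Y}\frac{f(v)^2}{|N_v|}\]
is finite. The adjacency operator is given by $(Af)(v)=\sum_{w\sim v}f(w)$. We have
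\[\langle Af,h\rangle_N=\sum_{(v,w)}\frac{f(w)h(v)}{|N_v\cap N_w|},\]
where $(v,w)$ runs over representatives of the $N$-orbits of oriented edges. Thus $A$ is a bounded self-adjoint operator on $\ell^2_N$.

Suppose that $N_0$ has finite index in $N$. The orbit of a coset $N_0n$ under right multiplication by $N_v$ has $|N_v|/|(N_0)_{nv}|$ elements. Summing over these orbits gives
\begin{equation}\label{eq:norms}
\|f\|_{N_0}^2=[N:N_0]\,\|f\|_N^2
\end{equation}
for every $N$-invariant function $f$. In particular, $\ell^2_N$ is a closed $A$-invariant subspace of $\ell^2_{N_0}$.

The next lemma says that this subspace accounts for the whole top of the spectrum. Its proof follows the usual Perron--Frobenius argument, in which a function is compared with its absolute value.

\begin{lemma}\label{lem:gap}
Let $G$ act geometrically on $Y$, and let $N_0\leq N$ be normal subgroups of $G$ with $[N:N_0]<\infty$. Let $r$ be the maximum of the spectrum of $A$ on $\ell^2_{N_0}$. Then there is $\varepsilon>0$ such that the spectral subspace of $A$ on $\ell^2_{N_0}$ for the interval $(r-\varepsilon,r]$ is contained in $\ell^2_N$.
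\end{lemma}
\begin{proof}
Let $t_1=1,t_2,\ldots,t_m$ be representatives for the cosets of $N_0$ in $N$. The finite group $N/N_0$ acts isometrically on $\ell^2_{N_0}$ with fixed subspace $\ell^2_N$. Hence the orthogonal complement $W$ of $\ell^2_N$ consists of the functions $f\in\ell^2_{N_0}$ such that
\begin{equation}\label{eq:meanzero}
\sum_{j=1}^m f(t_jv)=0\qquad\text{for all }v\in Y.
\end{equation}
It suffices to show that $r$ is not in the spectrum of $A$ on $W$.

Let $v_1,\ldots,v_l$ represent the $G$-orbits on $Y$ and put $R=\max_{i,j}d(v_i,t_jv_i)$. We claim that, for all $v\in Y$ and $n\in N$, the orbit $N_0nv$ meets the ball of radius $R$ around $v$. Indeed, write $v=gv_i$ with $g\in G$ and choose $j$ with $g^{-1}ng\in N_0t_j$. Since $N_0$ is normal in $G$, the orbit $N_0nv$ contains $gt_jv_i$, and $d(v,gt_jv_i)\leq R$. Consequently, if $p(z)=1+z+\cdots+z^R$, then
\begin{equation}\label{eq:nearby}
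h(nv)\leq (p(A)h)(v)
\end{equation}
for every non-negative $N_0$-invariant function $h$.

Suppose that $r$ is in the spectrum of $A$ on $W$. Choose unit vectors $f_k\in W$ with $\langle Af_k,f_k\rangle\to r$. Since
\[\langle Af_k,f_k\rangle\leq\langle A|f_k|,|f_k|\rangle\leq r\]
and $r-A$ is a bounded positive operator, both $(r-A)f_k$ and $(r-A)|f_k|$ tend to $0$. The same is then true of $(r-A)f_k^{\pm}$, where $f_k^\pm=(|f_k|\pm f_k)/2$. As $f_k^+$ and $f_k^-$ have disjoint supports, we obtain
\[\langle p(A)f_k^+,f_k^-\rangle=p(r)\langle f_k^+,f_k^-\rangle+o(1)=o(1).\]
On the other hand, \eqref{eq:meanzero} and \eqref{eq:nearby} give
\[f_k^-(v)\leq\sum_{j=1}^m f_k^-(t_jv)=\sum_{j=1}^m f_k^+(t_jv)\leq m\,(p(A)f_k^+)(v)\]
for every $v$. Therefore $\|f_k^-\|^2\leq m\langle p(A)f_k^+,f_k^-\rangle\to0$. Replacing $f_k$ by $-f_k$ shows that $\|f_k^+\|\to 0$ as well. This contradicts $\|f_k\|=1$.
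\end{proof}

\begin{theorem}\label{thm:core}
Let $\Gamma$ be a finitely generated group acting on a graph $Y$. Let $G\leq\Gamma$ act geometrically on $Y$, and let $N$ be a normal subgroup of $G$. Suppose that $\Gamma$ commensurates both $G$ and $N$, and let $M$ be the normal closure of $N$ in $\Gamma$. Then every $M$-orbit in $Y$ is a finite union of $N$-orbits.
\end{theorem}
\begin{proof}
Let $\Sigma$ be a finite symmetric generating set of $\Gamma$ containing $1$. The subgroup $\bigcap_{s\in\Sigma}sNs^{-1}$ has finite index in $N$. It is normalized by $\bigcap_{s\in\Sigma}sGs^{-1}$, and so it has only finitely many $G$-conjugates. Their intersection $N_0$ is normal in $G$ and has finite index in $N$. It therefore has finite index in $sNs^{-1}$ for each $s\in\Sigma$.

Take $r$ and $\varepsilon$ as in Lemma~\ref{lem:gap}, and let $E$ be the spectral subspace of $A$ on $\ell^2_{N_0}$ for $(r-\varepsilon,r]$. It is non-zero, because $r$ belongs to the spectrum. By the lemma $E\subseteq\ell^2_N$, so $E$ is also the spectral subspace of $A$ on $\ell^2_N$ for this interval.

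The group $\Gamma$ acts on the functions on $Y$ by $(\gamma f)(v)=f(\gamma^{-1}v)$, and this action commutes with $A$. An element $s\in\Sigma$ maps $\ell^2_N$ isometrically onto $\ell^2_{sNs^{-1}}$. In view of \eqref{eq:norms}, it thus defines a map $\ell^2_N\to\ell^2_{N_0}$ which is a multiple of an isometry and commutes with $A$. Such a map respects spectral subspaces, whence $sE\subseteq E$. It follows that $E$ is a $\Gamma$-invariant space of functions. Since $N$ acts trivially on $E$, so does $M$.

Choose $f\in E$ and $v\in Y$ with $f(v)\neq0$. Then $f$ is a non-zero constant on $Mv$. The orders $|N_w|$ are bounded and $\|f\|_N<\infty$, so $Mv$ contains only finitely many $N$-orbits. Any other $M$-orbit lies within bounded distance of $Mv$, and so has the same property by local finiteness.
\end{proof}

\section{Quotients of lattices in products}\label{sec:lattices}
Throughout this section, $\Gamma$ is a group acting on two graphs $Y_1$ and $Y_2$ in such a way that the diagonal action on $Y_1\times Y_2$ is geometric. Examples are the cocompact lattices in $\Aut(T_1)\times\Aut(T_2)$, for regular trees $T_1$ and $T_2$, and in particular the groups $\Gamma(\atm)$. The group $\Gamma$ is finitely generated. If $y$ is a vertex of one factor, then $\Gamma_y$ acts geometrically on the other factor, and it is commensurated by $\Gamma$ because the graphs are locally finite.

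For a normal subgroup $M$ of $\Gamma$, let $M\backslash Y_i$ be the graph whose vertices are the $M$-orbits, two distinct orbits being adjacent if they contain adjacent vertices. The group $\Gamma/M$ acts on $M\backslash Y_1\times M\backslash Y_2$ with finitely many orbits. Since $M$ is factored out of each graph separately, the stabilizers of this action may be infinite.

\begin{proposition}\label{prop:onestep}
Let $N$ be a normal subgroup of $\Gamma$, let $y$ be a vertex of $Y_1$ or of $Y_2$, and let $M$ be the normal closure of $N_y$ in $\Gamma$. Then $\Gamma/M$ acts geometrically on $M\backslash Y_1\times M\backslash Y_2$.
\end{proposition}
\begin{proof}
We may assume that $y\in Y_2$. The subgroup $N_y=N\cap\Gamma_y$ is normal in $\Gamma_y$ and is commensurated by $\Gamma$. Fix $v\in Y_1$. By Theorem~\ref{thm:core}, the orbit $Mv$ is a finite union of $N_y$-orbits. As $\Gamma_y\cap\Gamma_v$ is finite, $N_y$ therefore has finite index in the subgroup
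\[K=\{g\in\Gamma_y: gv\in Mv\}.\]
The stabilizer of $(Mv,My)$ in $\Gamma/M$ is $KM/M$, which is a quotient of $K/N_y$ and hence finite. All the other vertex stabilizers are commensurable with this one.
\end{proof}

For a normal subgroup $N$ of $\Gamma$, put
\[N^\flat=\langle N_y: y\in Y_1\sqcup Y_2\rangle.\]
This is again normal in $\Gamma$. We call a subgroup of a group $\Lambda$ \emph{virtually central} if some finite index subgroup of it is centralized by a finite index subgroup of $\Lambda$. We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $N$ be a normal subgroup of $\Gamma$.
\begin{enumerate}
\item The group $\Gamma/N^\flat$ acts geometrically on $N^\flat\backslash Y_1\times N^\flat\backslash Y_2$.
\item Every element of $N/N^\flat$ has a finite conjugacy class in $\Gamma/N^\flat$.
\item If $N$ is the normal closure of a finite set, then the vertex stabilizers of $\Gamma/N$ on $N\backslash Y_1\times N\backslash Y_2$ are virtually central in $\Gamma/N$. If, in addition, $\Gamma/N$ has no non-trivial finite conjugacy class, then this action is geometric.
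\end{enumerate}
\end{theorem}
\begin{proof}
Let $y_1,\ldots,y_k$ represent the $\Gamma$-orbits on $Y_1\sqcup Y_2$, and let $M_i$ be the normal closure of $N_{y_1}\cup\cdots\cup N_{y_i}$. Then $M_0=1$ and $M_k=N^\flat$. Suppose that $\Gamma/M_{i-1}$ acts geometrically on $M_{i-1}\backslash Y_1\times M_{i-1}\backslash Y_2$. The stabilizer of the vertex $M_{i-1}y_i$ in $N/M_{i-1}$ is the image of $N_{y_i}$, and its normal closure is $M_i/M_{i-1}$. Proposition~\ref{prop:onestep} now shows that $\Gamma/M_i$ acts geometrically on $M_i\backslash Y_1\times M_i\backslash Y_2$. This proves (1) by induction.

Fix $v\in Y_1$ and $y\in Y_2$. Let $n\in N$, and let $C$ be the subgroup of elements of $\Gamma$ that commute with $n$ modulo $N^\flat$. If $g\in G_0=\Gamma_y\cap n^{-1}\Gamma_yn$, then $ngn^{-1}g^{-1}\in N_y$. Thus $G_0\leq C$, and likewise $C$ contains a finite index subgroup $H_0$ of $\Gamma_v$. Since $G_0$ has finitely many orbits on $Y_1$, the group $\Gamma$ is a finite union of double cosets $G_0\gamma H_0$. Since $H_0$ is commensurated, each $\gamma H_0$ is covered by finitely many cosets $H_0\gamma'$. So $\Gamma$ is a finite union of sets $G_0H_0\gamma'\subseteq C\gamma'$, which proves (2).

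To prove (3) we may, by (1), replace $\Gamma$ by $\Gamma/N^\flat$ and $Y_i$ by $N^\flat\backslash Y_i$. By (2), the group $N$ is then generated by finitely many elements with finite conjugacy classes. Its centralizer $\Gamma_0$ therefore has finite index in $\Gamma$, and in particular is finitely generated. Let $\Delta$ be the stabilizer in $\Gamma$ of a vertex $(Nv,Ny)$. Given $\gamma\in\Delta$, choose $n_1,n_2\in N$ with $\gamma v=n_1v$ and $\gamma y=n_2y$. For $s\in\Gamma_0$ we have
\[d(\gamma^{-1}s\gamma v,v)=d(sn_1v,n_1v)=d(sv,v),\]
and similarly $d(\gamma^{-1}s\gamma y,y)=d(sy,y)$. As the action on $Y_1\times Y_2$ is geometric, $s$ has only finitely many $\Delta$-conjugates. Letting $s$ run over a finite generating set of $\Gamma_0$, we find that a finite index subgroup of $\Delta$ centralizes $\Gamma_0$. Hence $\Delta/N$ is virtually central. The last assertion follows, because an element centralized by a finite index subgroup has a finite conjugacy class.
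\end{proof}

\begin{corollary}\label{cor:product}
Let $N$ be a normal subgroup of $\Gamma$, and let $v\in Y_1$ and $y\in Y_2$.
\begin{enumerate}
\item The image of $N^\flat$ in $\Aut(Y_1)\times\Aut(Y_2)$ is a cocompact lattice in the product of the closures of its two projections.
\item The group $\Gamma/N^\flat$ is quasi-isometric to the direct product of the images of $\Gamma_v$ and $\Gamma_y$ in $\Gamma/N$. In particular, if both images have polynomial (respectively, subexponential) growth, then so does $\Gamma/N$.
\end{enumerate}
\end{corollary}
\begin{proof}
The product of the two closures acts transitively on $N^\flat v\times N^\flat y$ with compact stabilizers. So for (1) it is enough to show that $N^\flat$ has finitely many orbits on this set. An element of $\Gamma$ that maps one point of the set to another stabilizes the set. Hence the stabilizer of the set in $\Gamma$ has finitely many orbits on it. This stabilizer contains $N^\flat$ with finite index by Theorem~\ref{thm:main}(1).

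Since $N^\flat\cap\Gamma_y=N_y$, the stabilizer of $N^\flat y$ in $\Gamma/N^\flat$ is isomorphic to $\Gamma_y/N_y$, which is the image of $\Gamma_y$ in $\Gamma/N$. By Theorem~\ref{thm:main}(1), it acts geometrically on $N^\flat\backslash Y_1$. The same holds with the factors exchanged, and (2) follows from the \v{S}varc--Milnor lemma.
\end{proof}

\begin{corollary}\label{cor:presentation}
Let $\atm=(Q,X,\delta,\lambda)$ be a bireversible automaton and let $\pi\colon\Gamma(\atm)\to\Lambda$ be a homomorphism onto a finitely presented group. Then $\langle\pi(Q)\rangle\cap\langle\pi(X)\rangle$ is virtually central in $\Lambda$.
\end{corollary}
\begin{proof}
The kernel of $\pi$ is the normal closure of a finite set, and the given intersection is the stabilizer of the base vertex in the product of the two quotient graphs. Now apply Theorem~\ref{thm:main}(3).
\end{proof}

\begin{remark}
Suppose that $N\backslash Y_1$ and $N\backslash Y_2$ are finite, which is the situation of the normal subgroup theorems in~\cite{BM00,BS06}. In each factor choose a finite set of orbit representatives, and for each neighbor of this set choose an element of $N$ moving it into the set. By connectedness, the normal closure $N'$ of these finitely many elements has finitely many orbits on each factor. The stabilizers in Theorem~\ref{thm:main}(3) then have finite index in $\Gamma/N'$. We recover the fact that $\Gamma/N$ is virtually abelian.
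\end{remark}

\section{Radicals of bireversible automaton groups}\label{sec:radicals}
In this section $G$ is generated by a bireversible automaton over $X$. By \eqref{eq:sections} and Lemma~\ref{lem:sigma}, the map $\sigma_x$ restricts to an isomorphism from $\Stab_G(x)$ onto a finite index subgroup of $G$. We call a subgroup $N$ of $G$ \emph{stable} if $\sigma_x(\Stab_N(x))$ is commensurable with $N$ for every $x\in X$. This condition controls the sections of $N$ only one level at a time, with a loss of finite index at each level. For normal subgroups, the losses do not accumulate.

\begin{theorem}\label{thm:selfsimilar}
A normal subgroup $N$ of $G$ has finite index in a self-similar subgroup of $G$ if and only if it is stable.
\end{theorem}
\begin{proof}
Suppose that $N$ is stable. Let $\Gamma\leq\Aut(Y_G)$ be generated by $\rho(G)$ and the maps $\sigma_x$ with $x\in X$. It is finitely generated, and by Lemma~\ref{lem:sigma} it commensurates both $\rho(G)$ and $\rho(N)$. Let $M$ be the normal closure of $\rho(N)$ in $\Gamma$, and let $K\subseteq G$ be the $M$-orbit of the vertex $1$. Then $K$ contains $N$, and it is a finite union of cosets of $N$ by Theorem~\ref{thm:core}.

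The group $\Gamma$ permutes the $M$-orbits. If $k\in K$, then $\rho_k(k)=1$, and so $Kk^{-1}=\rho_k(K)=K$. Thus $K$ is a subgroup. Each $\sigma_x$ fixes $1$ and hence preserves $K$, so $K$ is self-similar.

Conversely, let $K$ be a self-similar subgroup. Since $\sigma_x$ has finite orbits on $G$, we have $\sigma_x(K)=K$. If $g,h\in K$ and $g(x)=h(x)$, then $h|_x=g|_x\,(g^{-1}h)|_x$ and $g^{-1}h\in\Stab_K(x)$. Hence $\sigma_x(\Stab_K(x))$ has index at most $|X|$ in $K$. So $K$ is stable, and therefore so is each of its finite index subgroups.
\end{proof}

Let $\mathcal C$ be a class of groups that is closed under taking subgroups and such that every group $H$ has a largest normal subgroup $\Rad_{\mathcal C}(H)$ belonging to $\mathcal C$. Examples are the classes of locally finite groups, torsion groups, elementary amenable groups, amenable groups and groups without non-abelian free subgroups.

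\begin{corollary}\label{cor:radical}
The group $\Rad_{\mathcal C}(G)$ has finite index in a self-similar subgroup of $G$. That subgroup is a directed union of bireversible automaton groups over $X$, each of which is virtually in $\mathcal C$.
\end{corollary}
\begin{proof}
Let $G_1$ have finite index in $G$, with normal core $G_2$. Since $\Rad_{\mathcal C}(G_2)$ is characteristic in $G_2$, we have
\[\Rad_{\mathcal C}(G)\cap G_2=\Rad_{\mathcal C}(G_2)=\Rad_{\mathcal C}(G_1)\cap G_2.\]
Thus $\Rad_{\mathcal C}(G_1)$ is commensurable with $\Rad_{\mathcal C}(G)$. The isomorphism $\sigma_x$ carries the radical of $\Stab_G(x)$ to the radical of its image, so $\Rad_{\mathcal C}(G)$ is stable. Now apply Theorem~\ref{thm:selfsimilar} and Lemma~\ref{lem:union}.
\end{proof}

For instance, if $G$ has an amenable normal subgroup that is not locally finite, then $G$ contains an infinite amenable bireversible automaton group. The same holds with ``torsion'' in place of ``amenable''. Moreover, the study of locally finite normal subgroups is reduced to that of finite self-similar groups. We illustrate this using a theorem of Glauberman~\cite{Gla69,Gla71}: if $P$ is a finite $2$-group, $\varphi$ is an isomorphism between two subgroups of index $2$ in $P$, and no non-trivial normal subgroup of $P$ is mapped onto itself by $\varphi$, then $P$ has nilpotency class at most $2$.

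\begin{corollary}\label{cor:binary}
If $|X|=2$, then every locally finite normal subgroup of $G$ is nilpotent of class at most $2$.
\end{corollary}
\begin{proof}
Write $X=\{0,1\}$. By Corollary~\ref{cor:radical}, it suffices to consider a non-trivial finite self-similar subgroup $P$ of $G$. It is a $2$-group, and by self-similarity it contains an element $a$ exchanging the two letters. Hence $\sigma_0$ restricts to an isomorphism from $\Stab_P(0)$ onto a subgroup of index $2$ in $P$. Suppose that $B\leq\Stab_P(0)$ is normal in $P$ and that $\sigma_0(B)=B$. For $b\in B$ we have
\[b|_1=a|_0\,(a^{-1}ba)|_0\,(a|_0)^{-1}\in B.\]
So $B$ is self-similar and fixes both letters, whence $B=1$. Glauberman's theorem completes the proof.
\end{proof}

\section{Examples}

\begin{example}
Let $\atm$ be one of the bireversible automata of~\cite{SS20}, so that $\mathbb G(\atm)\cong R^+\wr\Z$ acts on $R[[t]]$ by affine maps, for a finite commutative ring $R$. The locally finite radical consists of the translations in the group. A section of a translation is a translation, so here the radical is itself self-similar.

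Sending each state to $(1,0)$ and each letter to $(0,1)$ defines a homomorphism from $\Gamma(\atm)$ onto $\Z^2$. Its kernel $M$ is normally generated by the elements $q^{-1}q'$ and $x^{-1}x'$, with $q,q'\in Q$ and $x,x'\in X$. Hence $M=M^\flat$, and the quotient lattice is $\Z^2$ acting on a product of two lines. Now let $N$ be the kernel of the map onto $\Z$ that sends every generator to $1$. Then $N^\flat=M$ and $N/N^\flat\cong\Z$. Each quotient graph for $N$ is a single vertex, with stabilizer $\Z$. Thus $N^\flat$ cannot be replaced by $N$ in Theorem~\ref{thm:main}(1), and the stabilizers in Theorem~\ref{thm:main}(3) can be infinite.
\end{example}

\begin{example}
Our second example shows that Corollary~\ref{cor:binary} fails badly over larger alphabets. Let $G$ be an infinite group generated by a bireversible automaton over $X$. Choose a finite non-abelian simple group $F$ and an injection $\psi\colon X\to F$. Put $X'=X\sqcup F$, set $\psi(a)=a$ for $a\in F$, and extend $\psi$ to a monoid homomorphism $(X')^*\to F$. Extend the automaton to $X'$ by letting each state copy the new letters without changing state. Extend it further to $X'\times F$ by letting it ignore and copy the second coordinate. Finally, add a state $t_s$ for each $s\in F$, with edges
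\[t_s\xrightarrow{\ (x,b)\,\mid\,(x,sb)\ }t_{s\psi(x)}\qquad(x\in X',\ b\in F).\]
Each letter permutes the old states and the new states, both in this automaton and in its inverse. So the automaton is bireversible.

It generates a group $B\rtimes G$, where $B$ is generated by the $G$-conjugates of the $t_s$. An element of $B$ is given by a function $\beta\colon(X')^*\to F$: it multiplies the second coordinate of each letter on the left by $\beta(w)$, where $w$ is the word formed by the preceding first coordinates. Thus $B$ embeds in a Cartesian power of $F$ and is locally finite. The element $g^{-1}t_1g$ corresponds to $w\mapsto\psi(g(w))$.

We claim that, for every finite subset $\Sigma\subseteq G$, the map
\[\Psi\colon(X')^*\to F^\Sigma,\qquad \Psi(w)=(\psi(g(w)))_{g\in\Sigma}\]
is onto. The words $w$ with $g|_w=g$ for all $g\in\Sigma$ form a submonoid on which $\Psi$ is a homomorphism. Its image is a subgroup $P$ containing the diagonal. Let $h\neq h'$ belong to $\Sigma$ and let $w\in X^*$ be a shortest word with $h(w)\neq h'(w)$. These two words differ only in their last letter, so $\psi(h(w))\neq\psi(h'(w))$. By reversibility, $w^k$ lies in the submonoid for some $k\geq1$, and then so does $waw^{k-1}$ for each $a\in F$. Hence $P$ contains
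\[\Psi(waw^{k-1})\Psi(w^k)^{-1}=\bigl(\psi(g(w))\,a\,\psi(g(w))^{-1}\bigr)_{g\in\Sigma}.\]
Since $F$ has trivial center, the coordinates at $h$ and $h'$ differ for some $a$. The diagonal is a maximal subgroup of $F\times F$, so $P$ projects onto every pair of coordinates. A subgroup of a finite product of non-abelian simple groups with this property is the whole product, and the claim follows.

By the claim, every relation among the elements $g^{-1}t_1g$ is a law of $F$. The subgroup they generate therefore maps onto $F^n$ for every $n$, and so $B$ is not virtually solvable. Taking $G=\Z/3\Z\wr\Z$, as in~\cite{BDR16}, we obtain a bireversible automaton group that is an extension of a locally finite group by $\Z$ but is not virtually solvable. It is amenable, and so it violates the Tits alternative.
\end{example}

\end{document}
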